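\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\calA{\mathcal A}
\def\calE{\mathcal E}
\def\calF{\mathcal F}
\def\calT{\mathcal T}
\def\li{\mathrm{Li}_2}
\def\Vol{\mathrm{Vol}}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\def\gr{\operatorname{gr}}
\def\ms{\operatorname{SS}}
\def\ve{\varepsilon}
\def\ty{\tilde y}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[Turaev--Viro growth equals volume for two-bridge knots]{Turaev--Viro growth
equals volume for two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

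\begin{abstract}
Chen and Yang conjectured that the Turaev--Viro invariants of a hyperbolic 3-manifold
grow exponentially, at a rate given by its volume. We prove their conjecture for the
complement of every hyperbolic 2-bridge knot. The main step is a sharp upper bound for
the colored Jones polynomials that is uniform in the color.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Kashaev's volume conjecture \cite{Kas} reads the volume of a hyperbolic knot $K$ from
one colored Jones polynomial at each root of unity. Yokota \cite{Yo} identified the
critical point equations of Kashaev's state sum with gluing equations. He isolated two
assumptions needed for a proof: the geometric critical point must be the highest one,
and the contour must be deformable to it. For 2-bridge knots, Ohtsuki--Takata \cite{OT}
and Garoufalidis--Yoon \cite{GY} identified the Hessian at that point with the adjoint
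torsion and with the 1-loop invariant. The equality of the last two is now known in
general \cite{MW}. These results are local. This paper concerns the global problem, in
the form of the volume conjecture that involves all colors at once.

More precisely, let $r$ be odd and let $\mathrm{TV}_r$ be the Turaev--Viro invariant at
$e^{2\pi i/r}$. Chen--Yang \cite{CY} conjectured that $\frac{2\pi}{r}\log\mathrm{TV}_r(M)$
tends to the volume of $M$ for every hyperbolic 3-manifold $M$. Known cases include the
complements of the figure-eight knot and the Borromean rings \cite{DKY} and of
fundamental shadow links \cite{BDKY}; see \cite{MWYY} for recent work on their fillings.
Chen--Zhu \cite{CZ} found the asymptotics of one color for twist knots by the method of
Ohtsuki \cite{Oh}, and Kalfagianni--Melby \cite{KM} proved exponential growth for
infinite families of 2-bridge knots.

\begin{theorem}
\label{thm.main}
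For every hyperbolic 2-bridge knot $K$,
\[
\lim_{r\to\infty,\ r\ \mathrm{odd}}\frac{2\pi}{r}\log \mathrm{TV}_r(S^3\setminus K)=\Vol(K)\,.
\]
\end{theorem}

Throughout, $N=r/2$ and $q=e^{2\pi i/N}$. Let $J_n$ be the $n$-th colored Jones
polynomial of $K$ at $q$, normalized to be $\pm[n]=\pm\sin(\pi n/N)/\sin(\pi/N)$ for the
unknot. By \cite[Thm.1.1]{DKY},
\[
\mathrm{TV}_r(S^3\setminus K)=\frac{4\sin^2(2\pi/r)}{r}\sum_{1\le n<N}|J_n|^2\,.
\]
Hence Theorem~\ref{thm.main} follows from the next statement.

\begin{theorem}
\label{thm.main2}
Let $n=n(r)<N$ be colors with $n/N\to\alpha\in[0,1]$, along any sequence of odd $r$.
\begin{itemize}
\item[(a)] We have $\limsup\frac{2\pi}{N}\log|J_n|\le\Vol(K)$.
\item[(b)] If $\alpha<1$ is close to $1$, then $\frac{2\pi}{N}\log|J_n|$ has a limit that
depends only on $\alpha$. This limit tends to $\Vol(K)$ as $\alpha\to1$.
\end{itemize}
\end{theorem}

We comment on the proof. We write $J_n$ as an integral of quantum dilogarithms and push
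its contour down by Morse theory. The strategy is that of Witten \cite{Wi}, and poles
and critical points at infinity enter as they do in analytic combinatorics \cite{BMP}.
To follow all Fourier modes at once, also through the singularities of the dilogarithm,
we use microsupports of sheaves with Tamarkin's extra variable \cite{KS,GS}. For
$\alpha$ near $1$ the geometric critical point is the highest one. It does contribute,
because the contour has non-zero intersection with a cycle of the kind used in
Teichm\"uller TQFT \cite{AK,BGP}, which we build from the angle structure of
Gu\'eritaud--Futer \cite{GF}.

The other colors are harder. There are critical points at infinity that do not come
from representations of the knot group, so volume rigidity does not bound their
values. We show instead that they do not contribute. We place $J_n$ in a family of sums
whose generic member has no critical points at infinity, so that its growth rate is a
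critical value. Exact recursions show that the growth rate changes by $O(\delta)$ under
a perturbation of size $\delta$. A critical point that escapes to infinity would change
it by a multiple of $\delta\log\delta$.

The contour deformation is quite general, but the proof uses two facts that are special
to 2-bridge knots.
\begin{itemize}
\item[(a)] The state sum is modeled on a triangulation that is known to be geometric.
\item[(b)] The space of states of a bridge sphere has a single index, so the recursions
are ordinary difference equations.
\end{itemize}

\section{From colored Jones polynomials to integrals}

\subsection{A product of $q$-Pascal matrices}

Write $(z)_k=\prod_{0\le i<k}(1-zq^i)$, and let $V_d$ be the space of vectors
$(\psi_0,\dots,\psi_{d-1})$, with standard basis $\delta_l$. For an operator $f$ on these
spaces, let $f^*$ be obtained by inverting $q$ and $s$ and reversing the coordinates. Put
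\[
M_{kl}=(-1)^lq^{l(l+1)/2}\binom kl_q,\qquad R_{kl}=M_{kl}\,s^l,\qquad L=R^*,\qquad s=q^{-n}.
\]
These matrices are of the type studied in \cite{AlK}.

Present $K$ as an alternating 4-plat whose crossings read $R\,\Omega\,R$, closed at both
ends by the caps on which a crossing $L$ acts as a curl. We record the word $\Omega$ by
signs $\ve_1,\dots,\ve_c$, with $+$ for $R$ and $-$ for $L$. Both signs occur, because $K$
is hyperbolic. Passing to the mirror image, we may assume that $\ve_c=+$. Put $\ve_0=+$,
and let $X_j$ be $R$ or $L$ according to $\ve_j$. We call the place just before the
$j$-th letter the $j$-th \emph{junction}, for $0\le j\le c+1$.

\begin{lemma}
\label{lem.sum}
Let $\chi(\psi)=\sum_ks^k\psi_k$ on $V_n$. Then
$|J_n|=|[n]|\cdot|\chi X_c\cdots X_0\delta_0|$. Moreover $\chi R^{-1}$ and $\delta_0$ are
eigenvectors of $L$ with the same eigenvalue.
\end{lemma}

\begin{proof}
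We work with generic $q=A^4$ and ignore overall signs and powers of $A$. The skein space
of a ball with four Jones--Wenzl projectors of size $n-1$ has a crossingless basis
$b_0,\dots,b_{n-1}$, in which $n-1-k$ arcs of $b_k$ join the two projectors exchanged by
a crossing $R$. Sliding that crossing past these arcs gives $(-1)^kA^{k(k+2)}$ times a
crossing of two bundles of $k$ strands. By \cite{Ya}, the latter equals
$\sum_lA^{2l^2-k^2}\binom kl_qb_l$. After dividing $b_k$ by $(-A^2)^k$, the two kinds of
crossing therefore act on linear functionals by $M$ and $M^*$.

The caps are $b_{n-1}$. Pairing with them is the functional that is fixed by $M^*$ and
takes the value $[n]^2$ on $b_{n-1}$. Consider the partial fraction expansion
\[
\sum_l\frac{M_{kl}}{1-zq^l}=\frac{(q)_k}{(z)_{k+1}}\,.
\]
With $z=q$, it shows that this functional is $[n]^2(1-q)f$, where $f_k=1/(1-sq^k)$. With
$z=s$, it gives $(Mf)_k=\Delta_k^{-1}/(1-s)$, where $\Delta_k=(sq)_k/(q)_k$. The last row
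of $M$ is $(s^{-k}\Delta_k)_k$. So $J_n/[n]$ is the pairing of $(s^{-k})_k$ with the image
of $(1,\dots,1)$ under a product of matrices $\Delta M\Delta^{-1}$ and
$\Delta M^*\Delta^{-1}$, one for each letter of $\Omega$.

Transposing and reversing the coordinates turns these matrices into
$\operatorname{diag}(s^k)M$ and $\operatorname{diag}(s^k)M^*$. Conjugating by
$\operatorname{diag}(s^k)$ turns them into $R$ and $L$. Since $R\delta_0=(1,\dots,1)$, the
formula follows. In this process $f$ and the last coordinate, which are both fixed by
$M^*$, become multiples of $\chi R^{-1}$ and $\delta_0$.
\end{proof}

\begin{example}
For $\Omega=LR$ and $n=2$ we have
$R=\left(\begin{smallmatrix}1&0\\1&-1/q\end{smallmatrix}\right)$,
$L=\left(\begin{smallmatrix}-q&1\\0&1\end{smallmatrix}\right)$ and
$\chi RLR\,\delta_0=-q^{-1}(q^2-q+1-q^{-1}+q^{-2})$. Up to a unit, this is the Jones
polynomial of $4_1$.
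\end{example}

Let $u,v:V_d\to V_{d-1}$ delete the last and the first coordinate, respectively. Put
$c_j=v$ if $\ve_j=+$ and $c_j=u$ if $\ve_j=-$. For integers $l\ge0$ and
$\kappa_0,\dots,\kappa_c\ge0$, define
\be
\label{eqn.Z}
Z(l,\kappa)=\chi\,c_c^{\kappa_c}X_c\cdots c_0^{\kappa_0}X_0\,\delta_l\,.
\ee
Here $X_j$ acts on $V_{d_j}$ with $d_j=n+\kappa_j+\dots+\kappa_c$, and $s=q^{-n}$ is
unchanged. Thus $|J_n|=|[n]\,Z(0,0)|$.

\subsection{Two integrals}

Let $E_+(z)=\sum_{k\ge0}z^k/(q)_k$ and $G_+z^k=(-1)^kq^{k(k+1)/2}z^k$, and define $E_-$ and
$G_-$ by inverting $q$. By the $q$-binomial theorem,
\[
E_+G_+E_+\,z^l=(-1)^lq^{l(l+1)/2}\sum_{k\ge l}\frac{(q^{l+1})_{k-l}}{(q)_{k-l}}\,z^k\,.
\]
Encode $\psi\in V_d$ by $F(z)=\sum\psi_kz^k$ when applying $R$, and by
$\sum\psi_kz^{d-1-k}$ when applying $L$. A letter of sign $\ve$ is then
$F\mapsto E_\ve G_\ve E_\ve F(s^\ve z)$. The coefficient above vanishes for $l<0\le k$. So
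terms of $F$ of degree outside $[0,d)$ do not affect the output in degrees $[0,d)$.
Finally,
\[
(G_\ve F)(y')=\text{const}\cdot\sqrt N\int F(-y'e^{\eta})\,\Gamma_\ve(\eta)\,d\eta,\qquad
\Gamma_\ve(\eta)=\exp\Big(\!-\frac{\ve N\eta^2}{4\pi i}+\frac\eta2\Big),
\]
where the constant has modulus $1/2\pi$. We take the contour to be a piecewise linear
graph over the imaginary axis, with $\re\eta=\ve\operatorname{sgn}(\im\eta)$ far out.

Give the $j$-th letter two variables $y_j$ and $y'_j$, with $y_j=-y'_je^{\eta_j}$. Passing
from one letter to the next shifts or reverses the coefficients. This is done by taking
the constant term in $y'_{j-1}$ against the kernel
\[
\frac{(y'_{j-1})^{-e_j}\,\sigma_j^{-\kappa'_j}}{1-\sigma_j},\qquad
\sigma_j=s^{\ve_j}y_j\,(y'_{j-1})^{-\ve_{j-1}\ve_j},\qquad
e_j=\begin{cases}\kappa_{j-1}&\text{if }\ve_{j-1}=\ve_j\,,\\ d_{j-1}-1&\text{otherwise},\end{cases}
\]
expanded in powers of $\sigma_j$. The integer $\kappa'_j\ge0$ is arbitrary, since it only
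adds terms of negative degree. Up to factors whose modulus is a constant times a power
of $N$, we obtain two formal expressions of the shape
\be
\label{eqn.int}
\int\prod_jE_{\ve_j}(y_j)E_{\ve_j}(y'_j)\Gamma_{\ve_j}(\eta_j)\cdot\omega,\qquad
\omega=\frac{y^{\boldsymbol e}}{\prod_j(1-\sigma_j)}\,d\log y\,.
\ee
\begin{itemize}
\item[(I)] For $Z(0,0)$ we start from $(1,\dots,1)$ and use the letters $1,\dots,c$, with
$\kappa'=0$. The kernels at the two ends are $1/(1-\sigma_1)$ and
$(y'_c)^{1-n}/(1-\sigma_{c+1})$, where $\sigma_1=s^{\ve_1}y_1$ and $\sigma_{c+1}=y'_c/s$.
\item[(II)] For $Z(l,\kappa)$ we use the letters $0,\dots,c$ and one more variable $y_*$.
The kernels at the two ends are $y_0^l$ and
$(y'_c)^{-\kappa_c}y_*^{1-n}/(1-\sigma_{c+1})(1-\sigma_{c+2})$, where $\sigma_{c+1}=y_*/y'_c$
and $\sigma_{c+2}=y_*/s$.
\end{itemize}
We always assume that $n/N\to\alpha$ and that the exponent vector satisfies
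$\boldsymbol e/N\to\boldsymbol\epsilon$. We use (II) only when $0<\alpha<1$ and $\kappa/N$,
$\kappa'/N$ are small. In statements that do not involve $N$, the letter $s$ means the
limit $e^{-2\pi i\alpha}$. Let $Y$ be the complex torus whose coordinates $y_i$ are all
the variables above, and let $H_j=\{\sigma_j=1\}$ and $H_I=\bigcap_{j\in I}H_j$.

\subsection{Deforming the contour}

For $0<\im\ell<2\pi+2\pi/N$, Faddeev's quantum dilogarithm is given by
\[
\log\Psi(\ell)=\int_{\re z=1/2}\frac{e^{z\ell}\,dz}{z(1-e^{2\pi iz})(1-e^{2\pi iz/N})}\,.
\]
Put $y=e^\ell$ and $\ty=e^{N\ell}$. As $N$ is half of an odd integer, $\ty$ changes sign
around $y=0$. Taking residues gives
\be
\label{eqn.psi1}
\Psi(\ell+2\pi i)=(1-\ty)\Psi(\ell),\qquad
\Psi(\ell)=\sum_{k<N}\frac{y^k}{(q)_k}+O(|y|^{N-1/4})\quad(y\to0).
\ee
Expanding the last factor of the denominator gives
\be
\label{eqn.psi2}
\log\Psi(\ell)=-\frac N{2\pi i}\li(y)-\frac12\log(1-y)+O(1/N)
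\ee
locally uniformly for $0<\im\ell<2\pi$. Rotating the two halves of the contour extends
\eqref{eqn.psi2} across both edges of this strip, away from $y=1$.

Define a sheaf on $\BC^\times$ of sequences, indexed by $r$, of holomorphic functions. At
$y=e^\ell$ with $0<\im\ell\le2\pi$, its germs are $\Psi(\ell)g(\ty)$, where $g$ does not
depend on $r$ and
\[
g\in\BC[\ty^{\pm1}]\ \text{ if }|y|=1,\qquad
g\in\BC[\ty^{\pm1},(1-\ty^2)^{-1}]\ \text{ if }|y|\ne1\,.
\]
This is consistent by \eqref{eqn.psi1}. Attach this sheaf to each variable of sign $+$,
its complex conjugate to each variable of sign $-$, and $\BC[\ty_*^{\pm1}]$ to $y_*$. Let
$\calE$ be their exterior product multiplied by $\prod_j\Gamma_{\ve_j}(\eta_j)$. It is a
sheaf on $Y$, because changing the branch of $\eta_j$ multiplies by a monomial in the
$\ty_i$. Let $\calF\subset\calE$ consist of the germs that are divisible by $1-\sigma_j^N$
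at points of $H_j$, for every $j$. Here $\sigma_j^N$ is the branch that equals $1$ on
$H_j$. For a germ $f$ of $\calF$, the form $f\omega$ is holomorphic near that point when
$r$ is large.

A germ of $\calE$ is a series in \emph{modes} $\ty^\nu\prod\Psi\prod\Gamma$, where we expand
in $\ty_i$ if $|y_i|<1$ and in $\ty_i^{-1}$ if $|y_i|>1$. The phase of a mode is
\[
\Phi_\nu=-\sum_j\ve_j\Big(\li(y_j)+\li(y'_j)+\frac{\eta_j^2}2\Big)
+2\pi i\langle\boldsymbol\epsilon+\nu,\log y\rangle\,.
\]
The \emph{height} of a germ at $y$ is the largest value of $\im\Phi_\nu(y)$ among its modes.
Let $\calF^{<t}$ be the subsheaf of germs of height less than $t$. Such a germ satisfies
$f\omega=O(e^{Nt/2\pi})$ near $y$. This follows from \eqref{eqn.psi2}, together with the
maximum principle near $y_i=1$ and near $H_j$.

A \emph{chain} is a finite sum of subanalytic simplices, each carrying a section of
$\calF$. Chains compute the compactly supported cohomology of $\calF$ \cite[\S9.2]{KS}.
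We can integrate $\omega$ over chains of middle dimension, and the integral over a
boundary is zero.

\begin{lemma}
\label{lem.cycle}
There is a chain $T$, independent of $r$ and with $\partial T$ in $\calF^{<0}$, such that
\eqref{eqn.int} equals $\int_T\omega+O(1)$. The same $T$ works after a bounded change of
the exponents.
\end{lemma}

\begin{proof}
Use the coordinates $\eta_j$ and $\tau_j$, where $\tau_j=y'_j/y'_{j-1}$ if the $j$-th letter
follows one of the same sign, and $\tau_j=y'_j$ otherwise. In (II) add
$\tau_{c+1}=\sigma_{c+1}$. When all $\tau_j$ are small, so are all $y_i$ and $\sigma_j$. The
pole of $y^{\boldsymbol e}$ along $\tau_j=0$ has order less than $N$.

Replace each $E_+$ by $\tilde\Psi=(1-\ty/2)\Psi$, and each $E_-$ by its conjugate. Integrate
each $\tau_j$ over a keyhole contour, which leaves $0$ along a ray, goes around a small
circle, and returns along the ray. Shrinking the circle and using \eqref{eqn.psi1} shows
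that this extracts the required constant term.

By \eqref{eqn.psi1}, continuation around $0$ multiplies $\tilde\Psi$ by $1+O(\ty^2)$. The two
passages along a ray therefore combine into a section of height at most
$C+2\pi\log|\tau_j|$. When several variables lie on their rays these logarithms add,
because every surviving term contains, for each of them, a factor $\ty_i^2$ that scales
with it. Along the contour of $\eta_j$ the height decreases like $-|\im\eta_j|$, and each
winding costs only a factor that is bounded independently of $r$. So we may cut off the
rays near $0$ and the contours of the $\eta_j$ far out.
\end{proof}

Let $D$ be the Bloch--Wigner function. It is continuous on $\BC\cup\{\infty\}$ and vanishes
at $0$, $1$ and $\infty$. Put $V(y)=-\sum_j\ve_j(D(y_j)+D(y'_j))$. We call a point of $Y$
\emph{regular} if no $y_j$ or $y'_j$ equals $1$. At such a point,
\be
\label{eqn.euler}
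\im\Phi_\nu=V+\sum_i\log|y_i|\,\frac{\partial\im\Phi_\nu}{\partial\log|y_i|}\,.
\ee

\begin{definition}
An \emph{approximate critical point} is a sequence of regular points, together with
multipliers $\mu_j\in\BC^\times$, such that
\be
\label{eqn.crit}
\exp\Big(y_i\frac{\partial\Phi_0}{\partial y_i}\Big)\prod_j\mu_j^{\deg_{y_i}\sigma_j}\to1
\ \text{ for each }i,\qquad \sigma_j\to1\text{ or }\mu_j\to1\ \text{ for each }j,
\ee
and such that $V$ converges. The limit of $V$ is its \emph{value}. A constant sequence is
a \emph{critical point}. It is \emph{non-degenerate} if $\mu_j\ne1$ for all
$j\in I=\{j:\sigma_j=1\}$ and the Hessian of $\Phi_0$ along $H_I$, in logarithmic
coordinates, is invertible.
\end{definition}

The following theorem is proved in Appendix~\ref{sec.app}.

\begin{theorem}
\label{thm.contour}
Let $t_0>0$. Suppose that every approximate critical point of value at least $t_0$ has a
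subsequence converging to a non-degenerate critical point.
\begin{itemize}
\item[(a)] If $T$ is null-homologous modulo $\calF^{<t_0}$, then
$\int_Ty^b\omega=O(e^{Nt_0/2\pi})$ for each integer vector $b$.
\item[(b)] Otherwise there is a finite non-empty set $P$ of critical points with a common
value $t\ge t_0$, and there are sequences $A_z$ with $\frac{2\pi}N\log|A_z|\to t$, such
that $\int_Ty^b\omega=\sum_{z\in P}A_z\,(z^b+o(1))$ for each $b$.
\end{itemize}
\end{theorem}

By \eqref{eqn.euler}, the value of a critical point is $\im\Phi_\nu$, for a mode $\nu$ that
is stationary there along $H_I$. Hence, in a smooth family of critical points with $s$
and $I$ fixed,
\be
\label{eqn.schlafli}
dV=2\pi\sum_i\log|y_i|\,d\epsilon_i\,.
\ee

\section{From critical points to representations}

\subsection{Orbits}
\label{sub.orbits}

Define two birational maps $(x,p)\mapsto(x',p')$ by
\[
\mathsf R:\ p'=x(1-sp),\ \ x'=\frac{1-p'}{sp}\,,\qquad\quad
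\mathsf L:\ p'=\frac{p}{x(sp-1)},\ \ x'=p\Big(1-\frac1{p'}\Big).
\]
They are exchanged by the substitution $(x,p,s)\mapsto(sx,1/p,1/s)$. A \emph{step} is a
solution of these equations with $sp,\,p'\notin\{0,1,\infty\}$. Its volume is
$D(sp)+D(p')$. By the five-term relation, this equals
\be
\label{eqn.five}
D(x)-D(x')+D(x'/x)\ \text{ for }\mathsf R,\qquad D(sx')-D(sx)-D(x'/x)\ \text{ for }\mathsf L\,.
\ee
An \emph{orbit} is a sequence of steps that follows the letters, each step starting where
the previous one ends.

A regular point of $Y$ gives a step from $(x_j^+,p_j^+)$ to $(x^-_{j+1},p^-_{j+1})$ for each
letter, where $sp_j^+=y_j^{-\ve_j}$ and $p_{j+1}^-=(y'_j)^{-\ve_j}$. The sum of the volumes
of these steps is $V$. Suppose that $\kappa/N$ and $\kappa'/N$ tend to $0$. Then
\eqref{eqn.crit} says that $\mu_j$ is $x_j^+$ or $1/(sx_j^+)$, according to the sign
$\ve_j$, and it implies the following conditions.
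\be
\label{eqn.junction}
\begin{aligned}
&\text{At an inner junction:}&&x_j^-=x_j^+,\ \text{ and }\ p_j^-=p_j^+\text{ or }x_j^+\in\{1,1/s\}.\\
&\text{At the end:}&&sp_{c+1}^-=1\text{ or }x^-_{c+1}\in\{1,1/s\}.\\
&\text{At the start of (I):}&&p_1^+=1\text{ or }x_1^+\in\{1,1/s\}.\\
&\text{At the start of (II):}&&x_0^+=e^{2\pi i\theta},\text{ where }\theta=\lim l/N.
\end{aligned}
\ee
For an approximate critical point, each equality means that the ratio of its two sides
tends to $1$.

\subsection{Parabolic meridians}

In this subsection $s=1$. Let $\Sigma$ be the four-punctured sphere. Each letter is a
Farey triangle, that is, an ideal triangulation of $\Sigma$ with two edges of each of
three slopes. Each junction is a Farey edge, and gives two flips, that is, a layer of two
tetrahedra. The layers $2,\dots,c$, with the two outer surfaces folded shut, form the
Sakuma--Weeks triangulation of $S^3\setminus K$ \cite{SW}. Eliminating $x$ from an orbit
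with $p_1=p_{c+1}=1$ gives
\be
\label{eqn.Y}
p_{j-1}^{\ve_{j-1}}p_{j+1}^{\ve_j}=(1-p_j^{\ve_{j-1}})(1-p_j^{\ve_j}),\qquad 2\le j\le c\,.
\ee
Give both tetrahedra of the $j$-th layer the shape $p_j$ at the flipped edges. Then the
product of the shapes around each edge telescopes to $1$ by \eqref{eqn.Y}.

We use two known results, which hold for hyperbolic 2-bridge links as well as knots. The
first is volume rigidity \cite{Fr}. Consider a representation of the link group in
$\mathrm{PSL}_2(\BC)$, with an equivariant choice of fixed points for the peripheral
subgroups. The signed volumes of the straightened tetrahedra have a sum of modulus at
most the hyperbolic volume, and equality forces the representation to be discrete and
faithful.

The second is due to Gu\'eritaud and Futer \cite[Sec.5 and Appendix]{GF}. Let
$\varphi_1=\varphi_{c+1}=0$ and put
\be
\label{eqn.angles}
\begin{aligned}
\beta_j=\beta'_j&=\tfrac12(\varphi_{j-1}+\varphi_{j+1})-\varphi_j&&\text{if }\ve_{j-1}=\ve_j\,,\\
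\beta_j,\ \beta'_j&=\tfrac12\big(\pi-\varphi_j\pm(\varphi_{j+1}-\varphi_{j-1})\big)&&\text{otherwise}.
\end{aligned}
\ee
Give the $j$-th layer the dihedral angles $\varphi_j$, $\beta_j$ and $\pi-\varphi_j-\beta_j$.
On the closed polytope where all these angles are non-negative, the total volume has a
unique maximum. It lies in the interior and gives the complete hyperbolic structure.

From now on $\varphi$ denotes this maximum. Let $p_j^\circ$ be the shape with
$\arg p^\circ_j=\varphi_j$ and $\ve_j\arg(1-(p_j^\circ)^{-\ve_j})=\beta_j$. Replacing $\ve_j$ by
$\ve_{j-1}$ in the last expression gives $\beta'_j$. These shapes solve \eqref{eqn.Y}: the
arguments agree by \eqref{eqn.angles}, and the moduli agree because the derivative of the
volume in $\varphi_j$ vanishes.

\begin{lemma}
\label{lem.top}
For $s=1$, every approximate critical point of (I) has value at most $\Vol(K)$. If
equality holds, then $x_1^+\to\infty$ and $x^-_{c+1}\to0$, and for $2\le j\le c$ we have
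$p_j^\pm\to p_j^\circ$ and $\lim x_j^\pm\ne1$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which all coordinates converge in $\BC\cup\{\infty\}$, and let
$x_j$ be the limit of $x_j^\pm$. If $x_j\ne1$, the $p_j^\pm$ have a common limit $p_j$, which
is $1$ at the two ends. With $P=p^\ve$ and $P'=(p')^\ve$, a step reads $P'=x(1-P)$ and
$x'=(1-P')/P$.

Suppose that $x_j=\infty$ and $p_j\ne1$. Then $j\le c$, and $|P'|/\max(1,|P|)\to\infty$ in the
next step. So $x_{j+1}=\infty$ and $p_{j+1}\ne1$. Repeating this contradicts the condition at
the end. Going backwards excludes $x_j=0$ with $p_j\neq1$ in the same way.

Call a junction \emph{good} if $x_j\ne1$ and $p_j\notin\{0,1,\infty\}$. If a step has $x\to1$
at one of its ends, then its volume tends to $0$ by \eqref{eqn.five}, and the equations of
the step show that neither end is good. Hence the value is $\sum2D(p_j)$, summed over the
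good junctions. At a good junction $x_j\notin\{0,\infty\}$, so each of its neighbors is good
or has $p=1$. Thus every maximal run of good junctions solves \eqref{eqn.Y} for a subword
of $\Omega$.

If that subword has only one sign $\ve$, then the $p_j^\ve$ are consecutive squares
$\sin^2k\vartheta/\sin^2\vartheta$. The final value $1$ forces $\vartheta$ to be real, so the run
has volume $0$. Otherwise the run has at most the volume of the hyperbolic link of the
subword. Take the geometric angles $\varphi_j$ of these links along their runs, and
$\varphi_j=0$ elsewhere. By \eqref{eqn.angles} this is a point of the closed polytope of
$\Omega$, and its volume is the sum of the volumes of the links. So the value is at most
$\Vol(K)$. Equality forces all inner junctions to be good, and then $p=p^\circ$ by
rigidity. The claims about the two ends follow from $p_1=p_{c+1}=1$.
\end{proof}

\subsection{Elliptic meridians}

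Now let $s\ne1$ and $\lambda=2-s-1/s$. Put $f_1=1-x$, $f_2=1-sx$, $f_3=f_2p-f_1$ and
\[
a_R=-\frac{f_2f_3}{sxp},\quad a_L=\frac{f_1f_3}x,\quad
a_+=-\frac{f_1f_2(1-sp)^2}{sp},\quad a_-=-\frac{f_1f_2(1-p)^2}{spx^2}\,.
\]
Direct substitution gives
\begin{gather}
a_+a_-=(a_R+a_L-\lambda)^2,\qquad a_++a_-=a_Ra_L-2(a_R+a_L-\lambda),\label{eqn.markov}\\
sx\,a_Ra_L+sf_1^2\,a_R+f_2^2\,a_L=0\,.\label{eqn.x}
\end{gather}
The map $\mathsf R$ pulls $(a_R,a_L,a_-)$ back to $(a_R,a_+,a_L)$, and $\mathsf L$ does the same
with $a_R$ and $a_L$ exchanged. So an orbit through the letters $0,\dots,c$ labels the
vertices of a strip of Farey triangles, as in \cite{Bo}. A junction has the labels
$a_R,a_L$ at its endpoints and $a_\pm$ at the two opposite vertices. The \emph{first label}
is $a_L$ at the junction $0$, and the \emph{last label} is $a_+$ at the junction $c+1$.

\begin{lemma}
\label{lem.strip}
Let the labels be Puiseux series satisfying \eqref{eqn.markov}. If two distinct vertices
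have labels without a pole, then no label has a pole.
\end{lemma}

\begin{proof}
For adjacent vertices this follows from \eqref{eqn.markov}. Otherwise consider the part of
the strip between the two vertices, and suppose that the largest order of a pole there is
$k>0$. It is attained at one endpoint of an inner edge. The other endpoint has no pole,
since otherwise $a_++a_-$ would have order greater than $k$. So $a_+a_-$ has order $2k$, and
both $a_\pm$ have order $k$. Repeating this at the next inner edge, we reach the end of the
strip, which is a contradiction.
\end{proof}

We call the labels \emph{reducible} if those of some triangle are $(\lambda,0,0)$ up to order.
By \eqref{eqn.markov}, the same is then true of every triangle. Put
$h(x)=D(x)-D(sx)+D(s)$, so that $h(1)=h(1/s)=0$.

\begin{lemma}
\label{lem.red}
If the labels of a sequence of steps converge to reducible ones, then the volume of the
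step is $h(x)-h(x')+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{eqn.x}, we have $x\to1$ at a junction where $(a_R,a_L)\to(\lambda,0)$, and $x\to1/s$
where $(a_R,a_L)\to(0,\lambda)$. For $\mathsf R$, either both $x$ and $x'$ tend to $1$, or one of
them tends to $1/s$. For $\mathsf L$ the roles of $1$ and $1/s$ are exchanged. In each case the
claim follows from \eqref{eqn.five}.
\end{proof}

\begin{lemma}
\label{lem.vol}
Consider a Puiseux family of orbits through the letters $0,\dots,c$, with $sp_{c+1}=1$,
$x_0\to1$ and $(1-x_0)p_0\to0$. Then $\lim V\le\Vol(K)$.
\end{lemma}

\begin{proof}
The last label is $0$ and the first tends to $0$, so all labels converge by
Lemma~\ref{lem.strip}. If the limit is reducible, then $x_{c+1}$ tends to $1$ or $1/s$, and
$V\to0$ by Lemma~\ref{lem.red}. Otherwise $a_R\not\to\lambda$ at the junction $0$, which forces
$p_0\to0$ and $p_1\to1$. Then $D(sp_1)$ and $D(p_{c+1})$ cancel in the limit, and
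\be
\label{eqn.layers}
V=\sum_{j=2}^c\big(D(p_j)+D(sp_j)\big)+o(1)\,.
\ee

Fix one puncture of $\Sigma$. In the triangulation of the $j$-th letter, three edges end
there: one just created, one about to be flipped, and a third. Give them the shear
coordinates $-1/(sp_j)$, $-p_{j+1}$ and $p_j/p_{j+1}$. Give the other edge of each slope
$s$ times the same coordinate. A flip of an edge with coordinate $X$ inverts $X$, and
multiplies the adjacent coordinates alternately by $1+X$ and $(1+1/X)^{-1}$ \cite{FG}. The
equations of the orbit say that our coordinates obey this rule.

They therefore define a single representation $\rho$ of $\pi_1\Sigma$, together with fixed
points $\xi$ of the meridians. The tetrahedra of the $j$-th layer have the shapes $p_j$ and
$sp_j$. The multipliers at the fixed points are the products of the coordinates at the
punctures, namely $s,s,s,1/s$. By the trace formula in shear coordinates, the curve of a
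slope with label $a$ has trace $\pm(2-a)$. The sign is $+$ for a lift to
$\mathrm{SL}_2(\BC)$ in which the four meridians have equal traces. This holds in the Fuchsian
case $s=1$, $p_j<0$, $p_{j+1}<0$, and in general by continuity.

The limit labels are not reducible and one of them is $0$, so the limit character is
irreducible. Hence we may assume that $(\rho,\xi)$ converges. In the limit, the curve
$\gamma$ of the first or of the last slope has trace $2$. So the two meridians on either side
of $\gamma$ share a fixed point. If $\rho(\gamma)\ne1$, both shared points are the fixed point of
$\rho(\gamma)$, which contradicts irreducibility. Thus the limit is a representation of the
knot group.

Orient $K$. Two of its strands cross $\Sigma$ upwards and two cross it downwards. So, by
switching to the other fixed point at one puncture, we obtain a choice $\xi'$ that is
equivariant for the knot group in the limit. The meridians at the vertices of any face
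generate $\pi_1\Sigma$. Hence three vertices of a tetrahedron never coincide in the limit,
and the volumes of all tetrahedra below are continuous. By volume rigidity, the sum
\eqref{eqn.layers} computed with $\xi'$ has a limit of modulus at most $\Vol(K)$.

It remains to compare $\xi$ with $\xi'$. Put the two fixed points of the switched meridian at
$0$ and $\infty$. By the five-term relation, the two sums differ by
$B_{\rm top}-B_{\rm bottom}$. Here $B=\sum_{i=0}^2D(P_{i+1}/P_i)$, and
$P_0,P_1,P_2,P_3=s^{\pm1}P_0$ are the consecutive neighbors of the puncture on the given
outer surface. The exponent of $s$ is the same on both surfaces. In the limit the folding
gives $P_2=P_0$, for a suitable starting index. So both terms tend to $D(s^{\pm1})$, and they
cancel.
\end{proof}

\section{Proof of the main theorem}

For $\alpha\in\{0,1\}$ we have $s=1$. Then Theorem~\ref{thm.main2}(a) follows from
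Lemma~\ref{lem.top} and Theorem~\ref{thm.contour}, applied to (I) with any $t_0>\Vol(K)$.
From now on $0<\alpha<1$.

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm.main2}(b)]
We use (I). Let $t_0<\Vol(K)$ be close to $\Vol(K)$, and let $\alpha$ be close to $1$. By
Lemma~\ref{lem.top} and a diagonal argument, an approximate critical point of value at least
$t_0$ has all its multipliers away from $1$, and its inner shapes near $p^\circ$. So it
subconverges to a point of $\bigcap_jH_j$, which is regular because $s\ne1$.

On $\bigcap_jH_j$ the two outer dilogarithms are constant, and the rest of the phase is
analytic near $(p^\circ,\alpha=1)$. Its Hessian there is invertible, because all $p_j^\circ$ lie
in the upper half-plane, which makes the imaginary part of the Hessian positive definite. So
there is exactly one such critical point. It is non-degenerate, and its value tends to
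$\Vol(K)$ as $\alpha\to1$. By Theorem~\ref{thm.contour}, it suffices to show that $T$ is not
null-homologous modulo $\calF^{<t_0}$.

We construct a proper map $\Xi:\BR^{2c}\to Y$ and a morphism of sheaves
$\Xi^{-1}\calF\to\BC$. Every variable other than $y'_c$ runs along a ray from $0$ to $\infty$.
The rays are determined by $\arg y'_j=-\ve_j\varphi_{j+1}$ and $\sigma_j>0$. Choose the branches
$\eta_j$ whose imaginary parts are close to $\ve_j\gamma_j$, where
$\gamma_j=\pi+\varphi_{j+1}-\varphi_j$. In these variables, the morphism takes the coefficient of
the mode $0$ in $f/\prod_{j\le c}(1-\sigma_j^N)$. We expand in $\sigma_j^N$ where $\sigma_j<1$ and
in $\sigma_j^{-N}$ where $\sigma_j>1$. The two expansions agree on germs of $\calF$ at $\sigma_j=1$.

The variable $y'_c$ runs along the real axis from $0$ to $1$, along the short arc to $s$, back
to $1$, and along the real axis to $\infty$. Write its germs as $\Psi(\ell+2\pi i)g(\ty)$, with
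$\ell$ the principal logarithm. At $y'_c=1$ the function $g$ has no pole in $\BC^\times$, and on
the arc it has a pole at most at $\ty=1$. Since $N-n$ is half of an odd integer,
$\sigma_{c+1}^N=-\ty$. In this variable, the morphism is a sum of residues of
\[
\frac{g(\ty)\,d\ty}{\ty\,(1+\ty)}\,.
\]
We take the residue at $0$ on the way to $s$, those at $0$ and $-1$ on the way back, and all
finite residues on $(1,\infty)$. This is consistent at $s$, where $g(-1)=0$, and at $1$.

A germ with non-zero image has height at least $\im\Phi_0+2\pi\sum_j\log^+|\sigma_j|$. As
$\alpha\to1$, this function differs by $o(1)(1+\|\log|y|\|)$ from a convex function $W$ of the
$\log|y_i|$, which we now describe. The two outer variables contribute
$3\pi\max(\xi,0)-(\pi+\varphi_j)\xi$, where $(\xi,j)$ is $(\log|y_1|,2)$ or $(\log|y'_c|,c)$.
These terms have a strict minimum at $\xi=0$. In the inner variables $\im\Phi_0$ is strictly
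convex. By \eqref{eqn.angles}, its differential at $p^\circ$ is
\[
-\sum_{j=2}^c\vartheta_j\,d\log|\sigma_j|,\qquad
\vartheta_j=\gamma_j-\beta_j=(\pi-\varphi_j-\beta_j)+\varphi_{j+1}\in(0,2\pi)\,.
\]
So $W$ has its unique minimum at $p^\circ$, and that minimum is $\Vol(K)$ by \eqref{eqn.euler}.
In particular $W$ grows at least linearly. Hence the morphism kills $\calF^{<t_0}$ when $\alpha$
is close to $1$, and it gives an intersection number with $T$ that depends only on the class
of $T$ modulo $\calF^{<t_0}$.

Choose the rays of the keyholes away from $\Xi$. Then $T$ meets $\Xi$ transversally, once for
each choice of branches of the $\eta_j$. At such a point, every term of the expansion is a
product of integer powers of the $\ty_j/\ty'_j$, coming from the branches, and of non-negative
powers of the $\ty_i$ and the $\sigma_j^N$. Evaluate its modulus where $|y_j|=|y'_j|<1$ and
$|\sigma_j|<1$. It follows that the term is constant only if all these powers are zero. So the
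intersection number is $\pm1$.
\end{proof}

\subsection{An algebra of difference operators}

We now treat $q$ and $s$ as indeterminates. Let $\calT$ be the algebra over
$\BQ[q^{\pm1},s^{\pm1},(1+q)^{-1}]$ with invertible generators $x,p,m,u$, which commute except
for $px=qxp$ and $um=qmu$. On $V_d$ we let $(x\psi)_k=q^k\psi_k$, $(p\psi)_k=\psi_{k+1}$ and
$m=q^{d-1}$, so that $v=up$. Those elements of $\calT$ in which every reference to a
non-existent coordinate has coefficient zero act on $\bigoplus_dV_d$. Examples are $u$, $v$,
\[
C=qsx+\frac1{sx}+(1-x)\Big(1-\frac1{sx}\Big)p^{-1},
\]
and $C^*$. Note that $x^*=x/m$, $p^*=p^{-1}$, $m^*=m^{-1}$ and $u^*=v$.

Let $\calA$ consist of the elements of $\calT$ that are polynomials in $u,v,C,C^*,m^{\pm1}$
when powers of $1-q$ are allowed in the denominators. This is a form of the skein algebra of
$\Sigma$ \cite{BP}, and the next lemma is an instance of the Laurent phenomenon. The
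\emph{symbol} of an element is obtained by setting $q=1$ and $m=1/s$. The symbols of $C$ and
$C^*$ are $2-a_R$ and $2-a_L$.

\begin{lemma}
\label{lem.alg}
Let $f\in\calA$.
\begin{itemize}
\item[(a)] We have $R^{-1}fR\in\calA$. Its symbol is the pull-back of the symbol of $f$ by
$\mathsf R$, with $u$ fixed. If $f$ is a polynomial in $C,C^*,m^{\pm1}$, then so is $R^{-1}fR$.
\item[(b)] There are $k_0$ and finitely many $f_i\in\calA$ such that
$fv^k=v^kf+v^{k-k_0}\sum_i(q^{ik}-1)f_i$ for all $k\ge k_0$. For every $k$ we have
$fv^k-v^kf\in(q-1)\calA$.
\end{itemize}
The same holds with $(R,\mathsf R,u,v)$ replaced by $(L,\mathsf L,v,u)$.
\end{lemma}

\begin{proof}
Put $w=x(u-qsv)$ and $o=x^{-1}(u-v)$. The two $q$-Pascal rules give $vR=Rw$ and $oR=qsRv$. The
$(k,l)$-entries of $CR$ and $RC$ both equal $R_{kl}(1-q^{k-l}+sq^{k+1}+s^{-1}q^{-l})$. Also $u$
and $m$ commute with $R$ and $C$. These identities hold for infinite sequences, with $m$ an
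indeterminate, and there $u$ is invertible. Multiplying out gives
\be
\label{eqn.vC}
vC=(1+s^{-1})u-qw-(qs)^{-1}o,\qquad Cv=(1+s^{-1})u-w-s^{-1}o\,.
\ee
So $w,o\in\calA$, and the identity
\[
R^{-1}gR=\frac{qgC-Cg}{1-q^2}+\frac{1+s^{-1}}{1+q}\,u
\]
holds for $g=v$. Conjugating by $R^{\pm1}$, it also holds for $g=w$ and $g=o/qs$. Applying $*$ to
\eqref{eqn.vC} shows that $uC^*$ is a linear combination of $v$, $m^{-1}w$ and $mo$. Cancelling
$u$, we find that $R^{-1}C^*R$ differs from $(qC^*C-CC^*)/(1-q^2)$ by a Laurent polynomial in $m$.
This proves (a), except that the coefficients might have poles at $q=1$.

Conjugation sends $p$ to $p'=x(1-qsp)$ and $x$ to $(1-p')(qsp)^{-1}$. These elements lie in
$\calT$, and their symbols are given by $\mathsf R$. Multiply $f$ by a monomial to make it a
polynomial in $x$ and $p$. Since $\calT/(q-1)$ is a domain, it follows that $R^{-1}fR\in\calT$,
with the stated symbol.

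For (b), decompose $f=\sum_if^{(i)}$ in $\calT$ so that $f^{(i)}v=q^ivf^{(i)}$. We claim that all
$v^{k_0}f^{(i)}$ lie in $\calA$ for some $k_0$. The generators $u$, $v$, $m^{\pm1}$ and $C^*$ have a
single component. For $C$ the claim is \eqref{eqn.vC}, and it passes to products. Now take
$f_i=v^{k_0}f^{(i)}$. The last assertion of (b) holds because $\calT/(q-1)$ is commutative.
\end{proof}

For generic $q$ the eigenvalues of $L$ on $V_n$ are distinct. Also $C^*$ commutes with $L$, and
$C^*\delta_0=(1+q^{-1})\delta_0$ on $V_n$ when $s=q^{-n}$. So Lemma~\ref{lem.sum} gives
\be
\label{eqn.chi}
\chi\,R^{-1}(1+q^{-1}-C^*)R=0\,.
\ee
Move the operator in \eqref{eqn.chi} to the right through $X_c\cdots X_0$, and call the result
$Q\in\calA$. Likewise move $c_j$ through $X_j\cdots X_0$ to obtain $\hat c_j\in\calA$. Their symbols
at $u=1$ are Laurent polynomials in the coordinates $(x,p)$ of the junction $0$. That of $Q$ is
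the last label. Along an orbit, that of $\hat c_j$ is a monomial in the $p_i$.

\begin{lemma}
\label{lem.coprime}
For $s\ne1$, the symbols of $Q$ and $\hat c_j$ have no common factor.
\end{lemma}

\begin{proof}
It suffices to show that the generic point of each component of the curve $Q=0$ starts an orbit.
Suppose not, and let the first failure occur at a letter $R$; the case of $L$ is symmetric. The
image of the component just before that letter is dense in the curve $sp=1$ or in the curve
$x(1-sp)=1$. On the first curve $a_+=0$, and this is not the last label. On the second, the label
$a_+$ of the next junction equals $\lambda\ne0$, so it is not the last label either. In both cases
two distinct vertices have constant labels. By Lemma~\ref{lem.strip}, all labels are constant.
But $a_R$ is not constant on either curve.
\end{proof}

\subsection{Two estimates}

Fix a non-principal ultrafilter on our sequence of $r$, and let $\gr(A)$ be the limit of
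$\frac{2\pi}N\log|A|$ along it. Fix an integer $b$ larger than twice the largest degree of $Q$ in
$p^{\pm1}$. We call $\theta\in(0,\alpha)$ \emph{generic} if $e^{2\pi i\theta}$ is transcendental over
$\BQ(s)$. Put
\[
\phi(\theta,\kappa)=\gr\Big(\max_{|l-\theta N|\le b}|Z(l,\kappa)|\Big),\qquad
\phi^+=\max(\phi,0)\,.
\]

\begin{lemma}
\label{lem.lip}
Let $\theta$ be generic. If $|\kappa|\le\delta N$ and $\delta$ is small, then
$|\phi^+(\theta,\kappa)-\phi^+(\theta,0)|=O(\delta)$. Changing $l=\lfloor\theta N\rfloor$ and $\kappa$
by bounded amounts gives values of $Z$ with $\gr\le\phi^+(\theta,\kappa)$.
\end{lemma}

\begin{proof}
Regard $Z_\kappa=Z(\cdot,\kappa)$ as a row vector. For a large constant $B$, put
\[
\|Z\|=\max_l|Z(l)|\,B^{-|l-\theta N|},\qquad U_\kappa=1+\|Z_\kappa\|\,.
\]
Insert a fixed element of $\calA$ in \eqref{eqn.Z} and move it to the right with
Lemma~\ref{lem.alg}. The error terms have the form $Z_{\kappa-e}f$. Here $0\le e\le\kappa$ lies in a
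fixed finite set, and $f$ is a band operator of bounded width with entries $O(\delta)$. Let
$U^*_\kappa$ be the largest of $U_\kappa$ and these $U_{\kappa-e}$. Applying this to \eqref{eqn.chi}
and to $c_j$ gives
\be
\label{eqn.err}
\|Z_\kappa Q\|=O(\delta)U^*_\kappa,\qquad
\|Z_{\kappa+1_j}-Z_\kappa\hat c_j\|=O(\delta)U^*_\kappa\,,
\ee
where $1_j$ is the $j$-th unit vector.

By Lemma~\ref{lem.coprime}, the ideal generated by the symbols of $Q$ and $\hat c_j$ contains a
non-zero polynomial $g_j(x)$ over $\BQ(s)$. Since $m=1/s+O(\delta)$, there are fixed band
operators $f,f'$ with $g_j(x)=Qf+\hat c_jf'+O(\delta)$. As $\theta$ is generic, the $g_j(q^l)$ and the
extreme coefficients in $p$ of the symbol of $Q$ are bounded away from $0$ for $l/N$ in a fixed
neighborhood of $\theta$. We have the trivial bound $|Z(l,\kappa)|\le e^{O(N)}$. So for large $B$,
the entries outside this neighborhood contribute less than $1$ to $\|Z_\kappa\|$. With
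\eqref{eqn.err} we obtain a constant $C_1$ such that
\[
U_\kappa\le C_1U_{\kappa+1_j}+C_1\delta\,U^*_\kappa\,.
\]
For small $\delta$, induction on $|\kappa|$ now gives $U_\kappa\le2C_1U_{\kappa+1_j}$ for all $j$.
Indeed, the earlier cases give $U_{\kappa-e}\le(2C_1)^{|e|}U_\kappa$, so the last term above is at most
$U_\kappa/2$. Thus $U^*_\kappa=O(U_\kappa)$, and \eqref{eqn.err} gives $U_{\kappa+1_j}=O(U_\kappa)$ as
well. So $\log U_\kappa=\log U_0+O(|\kappa|)$.

Finally, let $l$ lie in the neighborhood, with $|l-\theta N|>b$. The first relation in
\eqref{eqn.err} bounds $|Z(l,\kappa)|$ by a multiple of nearby entries that are closer to $\theta N$,
up to an error of norm $O(\delta)U_\kappa$. The multiple does not depend on $B$. So for large $B$ and
small $\delta$, these $l$ contribute at most $U_\kappa/2$ to the norm. Hence
$\gr(U_\kappa)=\phi^+(\theta,\kappa)$, and both claims follow.
\end{proof}

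\begin{lemma}
\label{lem.cap}
For every small $\zeta>0$ there is $\theta_\zeta>0$ such that the function
\[
\phi(\theta,0)+2\pi\theta\log\zeta-2\pi\int_0^\theta\log(2\sin\pi t)\,dt
\]
is non-decreasing on $(0,\theta_\zeta)$, and is at least $\gr(Z(0,0))$ there.
\end{lemma}

\begin{proof}
On $V_n$ we have $m=(qs)^{-1}$, so the coefficient of $p$ in $C^*$ is $(1-x/m)(1-1/(qx))$. Hence $C$
and $C^*$ remain Laurent polynomials after conjugation by $\operatorname{diag}((q)_k)$, which
replaces $p$ by $(1-qx)^{-1}p$. By Lemma~\ref{lem.alg}(a), the same is true of $Q$. The symbol of its
conjugate $\tilde Q$ is the last label, written in terms of $x$ and $z=(1-x)p$. At $x=1$ this is a
polynomial $F(z)$. On that line $a_R=\lambda$ and $a_L=(1-s)z$, so $F$ is non-constant by
Lemma~\ref{lem.strip}.

The row vector $\tilde Z_l=Z(l,0)/(q)_l$, extended by zero to $l<0$, satisfies $\tilde Z\tilde Q=0$.
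For $l\le\theta N$, the entries of $\tilde Q$ differ from those of $F(p)$ by $O(\theta)+o(1)$. Note that
$(\tilde Zp)_l=\tilde Z_{l-1}$. Put $G(k)=\max_{l\le k}\zeta^l|\tilde Z_l|$. Solving the recursion for
the lowest term of $F$ gives
\[
G(k)\le O(\zeta)\,G(k)+\big(O(\theta)+o(1)\big)\zeta^{-b}\,G(k+b)\qquad(k\le\theta N).
\]
So $G(k)\le\frac12G(k+b)$ for $k\le\theta_\zeta N$. The maximum that defines $G(k+b)$ is therefore
attained among the last $b$ entries. It follows that the function in the statement is
$\gr(G(\lfloor\theta N\rfloor+b))$, which has both properties.
\end{proof}

\subsection{The upper bound}

\begin{lemma}
\label{lem.generic}
In (II), suppose that the numbers $e^{2\pi i\epsilon_i}$ attached to the variables $y_j,y'_j$ are
algebraically independent over $\BQ(s)$. Then every approximate critical point has a subsequence
converging to a non-degenerate critical point.
\end{lemma}

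\begin{proof}
Pass to a subsequence along which all coordinates converge in $\BC\cup\{\infty\}$, and let $I$ be the
set of $j$ with $\sigma_j\to1$. It contains $c+1$ or $c+2$, since otherwise the equation for $y_*$
reads $s=1$. Because $s\ne1$, each $\sigma_j$ with $j\in I$ involves at most one dilogarithm variable
that tends to $1$, and $y'_c\not\to1$ if $I$ contains both $c+1$ and $c+2$. We can therefore move the
sequence onto $H_I$ while keeping the variables that tend to $1$ fixed. This preserves
\eqref{eqn.crit}.

Eliminating the multipliers turns \eqref{eqn.crit} into a condition $g_I(y)\to z_I$. Here $g_I$ is a
morphism, defined over $\BQ(s)$, from the regular part of $H_I$ to a torus of the same dimension. The
point $z_I$ is given by the exponents. It is generic over $\BQ(s)$, because the variables $y_j,y'_j$
determine the points of $H_I$. Over a Zariski open set containing $z_I$, the morphism $g_I$ is finite
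and \'etale, or has empty fibers. So the sequence subconverges to a critical point with invertible
Hessian. If $\mu_j=1$ for some $j\in I$, then $z_{I\setminus j}$ would lie in the image under
$g_{I\setminus j}$ of the hypersurface $H_I$ of $H_{I\setminus j}$. This is impossible for a generic
point.
\end{proof}

\begin{lemma}
\label{lem.orbit}
Let $\theta$ be small and generic, and suppose that $\phi(\theta,0)>\Vol(K)$. Then $\phi(\theta,0)$ is the
volume of an orbit with $x_0=e^{2\pi i\theta}$ and $sp_{c+1}=1$.
\end{lemma}

\begin{proof}
Fix a vector $\boldsymbol k$ whose entries are positive and linearly independent over $\BQ$. Use (II)
with $l=\lfloor\theta N\rfloor$ and $(\kappa,\kappa')=\lfloor\delta N\boldsymbol k\rfloor$. Recall that $Z$
does not depend on $\kappa'$. The exponents of the variables $y_j,y'_j$ are obtained from
$(l,\kappa,\kappa')$ by a unimodular affine map. So Lemma~\ref{lem.generic} applies for all but
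countably many small $\delta$, and bounded changes of the parameters realize multiplication by any
monomial in these variables. Such monomials separate the critical points, since these variables
determine the multipliers, and hence $I$ and $y_*$.

Apply Theorem~\ref{thm.contour} with $t_0=\Vol(K)$. By Lemma~\ref{lem.lip} we are in case (b). By linear
independence of characters, the largest growth rate among these integrals is the critical value $t$.
Using Lemma~\ref{lem.lip} again, we get $t=\phi(\theta,\kappa)=\phi(\theta,0)+O(\delta)$.

For small $\delta$ the critical points form finitely many Puiseux branches. So one branch satisfies
$V=\phi(\theta,0)+O(\delta)$ along a sequence $\delta\to0$. If $y_i$ has order $o_i\in\BQ$ in $\delta$ on
this branch, then \eqref{eqn.schlafli} gives
\[
V=V|_{\delta=0}+2\pi\Big(\sum_io_i\frac{d\epsilon_i}{d\delta}\Big)\delta\log\delta+O(\delta)\,.
\]
The sum must therefore vanish. The derivatives $d\epsilon_i/d\delta$ are zero for $y_0$ and $y_*$, and the
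others are linearly independent over $\BQ$. So all $p_j^\pm$ with $j\ge1$ converge in $\BC^\times$.

We check that the limit is regular. The equation $p_1^-=x_0(1-sp_0)$ shows that $p_0$ has a finite limit,
with $sp_0\ne1$. If this limit were $0$, then $x_1^\pm\to\infty$ and $p_1^\pm\to e^{2\pi i\theta}$. This is
impossible, since $x_1^+\to\infty$ requires $sp_1^+\to1$. Now the equations of a step bound each $x_j^-$
from above and each $x_j^+$ from below, and $x_j^-/x_j^+\to1$. At the end, $x_{c+1}^-\to0$ would force
both $p^-_{c+1}\to1$ and $sp^-_{c+1}=1$. So all the steps converge to steps. The limit satisfies
\eqref{eqn.junction} exactly, and its volume is $\phi(\theta,0)$.

Suppose that the limit is not an orbit with $sp_{c+1}=1$. Cut it at the junctions where $p_j^-\ne p_j^+$.
Each piece has an end with $x\in\{1,1/s\}$, so it has reducible labels. Also $x_{c+1}\in\{1,1/s\}$: either
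directly by \eqref{eqn.junction}, or because the last label is $0$ and \eqref{eqn.x} applies. By
Lemma~\ref{lem.red} the volume is $h(e^{2\pi i\theta})$, which is less than $\Vol(K)$ for small $\theta$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main2}(a)]
If the bound fails, we can choose the ultrafilter so that $\gr(Z(0,0))>\Vol(K)$. By Lemma~\ref{lem.cap},
we then have $\phi(\theta,0)>\Vol(K)$ for small $\theta$. The orbits with $sp_{c+1}=1$ form an algebraic
curve. So by Lemma~\ref{lem.orbit}, there is a Puiseux branch of such orbits with $x_0=e^{2\pi i\theta}$,
whose volume $V(\theta)$ equals $\phi(\theta,0)$ along a sequence $\theta\to0$. Let $o$ be the order of
$1/p_0$ in $\theta$. By \eqref{eqn.schlafli},
\[
V(\theta)=V(0)+2\pi o\,\theta\log\theta+O(\theta)\,.
\]
Lemma~\ref{lem.cap} gives $V(0)\ge\gr(Z(0,0))$. It also shows that
$(V(\theta)-V(0)-2\pi\theta\log\theta)/\theta$ tends to $+\infty$ along the sequence, since $\zeta$ is
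arbitrary. Hence $o<1$, which means that $(1-x_0)p_0\to0$. Lemma~\ref{lem.vol} now gives
$V(0)\le\Vol(K)$, a contradiction. This completes the proof of Theorems~\ref{thm.main2}
and~\ref{thm.main}.
\end{proof}

\appendix

\section{Microsupports and contours}
\label{sec.app}

Here we prove Theorem~\ref{thm.contour}. We use the following properties of the microsupport $\ms$ of a
sheaf \cite{KS}, which are collected in \cite[Sec.1]{GS}.
\begin{itemize}
\item[(S1)] The microsupport of one term of a distinguished triangle lies in the union of those of the
other two. That of a direct sum or an increasing union lies in the closure of the union of the
microsupports. For a smoothly bounded open set $U$, the non-zero covectors of $\ms(\BC_U)$ are the
outward conormals.
\item[(S2)] We have $\ms(F\boxtimes G)\subset\ms(F)\times\ms(G)$. If $a$ is the map that adds real
variables $t_1,\dots,t_k$, then each $(y,t;\xi,\tau)\in\ms(Ra_!F)$ is approximated by points of $\ms(F)$,
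in the sense that $y$ and $\xi$ converge, $\sum t_i\to t$, and each $\tau_i\to\tau$
\cite[Thm.1.16]{GS}.
\item[(S3)] Each $(z;\zeta)\in\ms(F\otimes G)$ comes from sequences $(z';\zeta')\in\ms(F)$ and
$(z'';\zeta'')\in\ms(G)$ with $z',z''\to z$, $\zeta'+\zeta''\to\zeta$ and $|z'-z''|\,|\zeta'|\to0$
\cite[Cor.6.4.5]{KS}.
\item[(S4)] Let $F$ be a sheaf on $Y\times\BR$ whose support is proper over $\BR$. Its direct image on
$\BR$ is locally constant away from the levels of the points where $\pm dt\in\ms(F)$. At a level with
finitely many such points, the jump is the direct sum of the local cohomology groups at those points
\cite[\S5.4]{KS}.
\end{itemize}
For a sheaf $F$ filtered by height, let $F^\sharp$ be the sheaf on the product with $\BR$ whose stalk at
$(y,t)$ is $F_y^{<t}$. We write $\tau$ for the coordinate dual to $t$.

We need one consequence of (S1). Let $G$ be a subsheaf of a sheaf that is constant along a coordinate
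$z$, and suppose that its stalks increase with $z$. Then $G$ is an increasing union of finite extensions
of sheaves $G'\boxtimes\BC_{(z_0,\infty)}$. So every covector of $\ms(G)$ is non-positive on $\partial_z$.
In particular $\tau\le0$ on $\ms(F^\sharp)$.

\begin{lemma}
\label{lem.ss}
Every point of $\ms(\calE^\sharp)$ with $\tau=-1$ has the form $(y,\im\Phi_\nu;\,d\im\Phi_\nu,-1)$, where
$y$ is regular and $\nu$ is a mode.
\end{lemma}

\begin{proof}
Consider first the sheaf $F$ of one dilogarithm, whose modes have the heights
$h_\nu=-\im\li(y)+2\pi\nu\log|y|$. Near a point $y\ne1$, the Laurent polynomials in $\ty$ give the subsheaf
$\bigoplus_\nu\BC_{\{t>h_\nu\}}$ of $F^\sharp$. The quotient does not depend on $t$, because every germ is a
Laurent polynomial plus a germ of arbitrarily low height. So the claim for $F$ holds at $y\ne1$, by (S1).

Near $y=1$, write the germs as $\Psi(\ell)g(\ty)$ with $\ell$ near $2\pi i$. By \eqref{eqn.psi1}, the set of
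allowed $g$ can only grow as $\im\ell$ increases. The derivative of the height of any germ with respect to
$\im\ell$ is $\log|1-y|$. So for each $k$, the stalks of $F^\sharp$ increase along
$\partial_{\im\ell}-k\,\partial_t$ in a neighborhood of $y=1$. A covector with $\tau=-1$ in that neighborhood
therefore has $\im\ell$-component at most $-k$. Hence there is no such covector over $y=1$.

The stalks are unions of finite dimensional filtered spaces, and the convolution of $\BC_{(t_1,\infty)}$
and $\BC_{(t_2,\infty)}$ is $\BC_{(t_1+t_2,\infty)}[-1]$. So $\calE^\sharp$ is locally the convolution of the
sheaves $F^\sharp$ of the single variables, up to a shift in degree and a translation of $t$ by a smooth
function. Now apply (S2). Convergence of the covectors keeps the modes bounded and each dilogarithm
variable away from $1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.contour}]
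On $H_j$, multiplication by $1-\sigma_j^N$ is injective and preserves heights. Imposing divisibility along
$H_j$ replaces a sheaf $F$ by the kernel of
\be
\label{eqn.ker}
F\longrightarrow F|_{H_j}/(1-\sigma_j^N)\,.
\ee
Doing this for one $j$ at a time builds $\calF^\sharp$, by distinguished triangles, from the sheaves
$\calE^\sharp\otimes\BC_{H_I}$.

Let $U=\{\|\log|y|\|<\Lambda\}$, with $\Lambda$ so large that $U$ contains $T$. Suppose that $-dt$ lies in
$\ms(\calF^\sharp\otimes\BC_U)$ at a point $(z,t)$ with $t\ge t_0$. By (S1), (S3) and Lemma~\ref{lem.ss},
there are a set $I$, regular points $y\to z$, points $\hat y\to z$ of $H_I$, modes $\nu$, covectors $\xi$
conormal to $H_I$, and numbers $k\ge0$, such that
\[
d\im\Phi_\nu(y)+\xi+k\,\langle\log|\hat y|,d\log|y|\rangle\to0,\qquad
|y-\hat y|\,|d\im\Phi_\nu(y)|\to0,\qquad \im\Phi_\nu(y)\to t\,.
\]
Moreover $k=0$ unless $\hat y\in\partial U$. Pair the first relation with the vector $\log|\hat y|$, which is
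tangent to $H_I$ because $|s|=1$. By \eqref{eqn.euler} we get
\[
t=V(y)-k\Lambda^2+o(1)\,.
\]
As $V$ is bounded, it follows that $k\Lambda=O(1/\Lambda)$ and $V(y)\ge t_0-o(1)$. Exponentiating the first
relation gives \eqref{eqn.crit}, with an error $O(1/\Lambda)$ and with multipliers given by $\xi$.

If such points $z$ lay on $\partial U$ for arbitrarily large $\Lambda$, a diagonal sequence would be an
approximate critical point of value at least $t_0$ that goes to infinity. This is excluded by the hypothesis.
So fix $\Lambda$ large. Then $k=0$, and $z$ is a non-degenerate critical point of value $t$. These points are
isolated and form a compact set, so they are finite in number. By (S4), the homology of $\calF^{<t}$ on $U$
changes, for $t\ge t_0$, only at their values, and it changes by a direct sum of local groups.

We compute the local group at $z$. Let $I=\{j:z\in H_j\}$. Since the multipliers $\mu_j$ with $j\in I$ are not
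$1$, no mode is stationary at $z$ along a larger stratum. The modes that are stationary along $H_I$ are the
products of a single one, $f_z$, with powers of the $\sigma_j^N$ for $j\in I$. The quotients in
\eqref{eqn.ker} identify all of them. So the local group is the same as for the constant subsheaf spanned by
$f_z$ on the complement of $\bigcup_jH_j$.

By the Morse lemma with parameters, there are holomorphic coordinates near $z$ in which $H_j=\{w_j=0\}$ and
the phase of $f_z$ is a constant plus $\sum_{j\in I}w_j+\sum_iz_i^2$. The local group is therefore
one-dimensional. It is generated by the product $T_z$ of small circles around the $H_j$ with a disc of steepest
descent in $H_I$, carrying the section $f_z$.

Part (a) follows from Stokes' theorem and the bound on germs of $\calF^{<t_0}$. In case (b), let $t\ge t_0$ be
the infimum of the heights of the chains in $U$ that are homologous to $T$ modulo $\calF^{<t_0}$. Then $t$ is a
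critical value. Up to a boundary and a chain in $\calF^{<t}$, we have $T=\sum_zn_zT_z$, where $z$ runs over the
critical points of value $t$. The constants $n_z$ do not depend on $r$ and are not all zero. A chain in
$\calF^{<t}$ has compact support, so its integral is exponentially smaller than $e^{Nt/2\pi}$.

On $T_z$, take the residues at the simple poles and apply the saddle point method, using \eqref{eqn.psi2}. For
finite $r$, the poles and the saddle point are within $o(1)$ of their limits, and the amplitude does not vanish.
So $n_z\int_{T_z}y^b\omega=A_z(z^b+o(1))$, with $\frac{2\pi}N\log|A_z|\to t$ whenever $n_z\ne0$.
\end{proof}

\end{document}
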